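\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PD}{\mathscr{P}}
\newcommand{\eps}{\epsilon}
\newcommand{\ed}{\mathfrak{e}}
\newcommand{\inner}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ex}[thm]{Example}
\newtheorem{defi}[thm]{Definition}

\title{Symplectic compactification of simple affine manifolds in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every closed affine manifold with positive and simple singularities, in the sense of Gross and Siebert, is the base of a Lagrangian torus fibration on a closed symplectic Calabi-Yau orbifold. The orbifold is a manifold under a unimodularity condition which always holds in dimension at most three. The discriminant has codimension two, and over its whole complement the fibration is the standard one given by the affine structure. This extends to all dimensions the three-dimensional theorem of Casta\~no-Bernard and Matessi, and removes the thickened discriminant and the stitched regions which that theorem requires.
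\end{abstract}

\maketitle

\section{Introduction}

A Lagrangian torus bundle with a Lagrangian section is determined by its base. Action-angle coordinates give the base $B_0$ an integral affine structure, with a lattice $\Lambda$ of integral tangent vectors, and identify the total space with
\[
X(B_0)=T^\ast B_0/2\pi\Lambda^\ast=\Hom(\Lambda,\R/2\pi\Z),
\]
see \cite{Dui}. The fibrations expected on Calabi-Yau manifolds \cite{SYZ} have singular fibres, and the affine structure exists only on the complement $B_0$ of a discriminant locus $\Delta\subset B$. The \emph{symplectic reconstruction problem} asks for the converse. Given an affine manifold with singularities, can $X(B_0)$ be compactified to a closed symplectic manifold fibred over $B$?

\medskip
In this article we solve this problem in every dimension for the positive and simple affine manifolds of Gross and Siebert \cite{GS1}. These are the manifolds from which, in the presence of a polarisation, they reconstruct the complex side of mirror symmetry \cite{GS2}.

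\medskip
In dimension two the problem is solved by focus-focus fibres. In dimension three Gross \cite{TMS} constructed a topological compactification. Casta\~no-Bernard and Matessi developed the theory of stitched fibrations \cite{CBM1} and used it to make this compactification symplectic \cite{CBM2}. Their theorem assumes that the negative vertices of $\Delta$ are straight. Near each such vertex it thickens $\Delta$ to codimension one, and the affine structure is lost along a disc over which the fibration is only piecewise smooth. Evans and Mauri \cite{EM} later found a local model of the negative vertex with a codimension two discriminant. Piecewise smooth fibrations with amoeba discriminant, of the kind conjectured in \cite{CBM1}, were constructed on non-compact conic bundles in \cite{AAK}. In arbitrary dimension, Ruddat and Zharkov \cite{RZ} announced a topological compactification. Other constructions start from an algebraic variety instead of an affine manifold, for instance those of Ruan \cite{Ruan} for toric hypersurfaces and of Fern\'andez de Bobadilla and Pe\l ka \cite{FP} on part of a maximal degeneration. To our knowledge there was no general symplectic compactification theorem in dimension four or more, and none without thickening in dimension three.

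\medskip
\noindent\textbf{Theorem.} Let $(B,\PD)$ be a closed, positive and simple tropical manifold of dimension $n$. There are a discriminant locus $\Delta\subset B$ of codimension two, a closed symplectic orbifold $X$ of dimension $2n$ and a continuous map $f:X\to B$ such that:
\begin{itemize}
\item[\textit{(i)}] over $B_0=B\setminus\Delta$ the map $f$ is the Lagrangian bundle $X(B_0)\to B_0$, and $X(B_0)$ is dense in $X$;
\item[\textit{(ii)}] every fibre $f^{-1}(b)$ is connected and Lagrangian, and has the \v Cech cohomology of the affine variety $Y_b$ in (\ref{eq:Yb});
\item[\textit{(iii)}] the zero section extends to a smooth Lagrangian submanifold which maps homeomorphically onto $B$, and fibrewise inversion extends to an anti-symplectic involution of $X$;
\item[\textit{(iv)}] $2c_1(X)=0$, and $c_1(X)=0$ if $B$ is orientable;
\item[\textit{(v)}] $X$ is a manifold if $(B,\PD)$ is unimodular, in particular if $n\leq3$.
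\end{itemize}

\medskip
No polarisation is needed, and the vertices of $\PD$ need not be rational. The statement should be read with three qualifications. The data $(B,\PD)$ leave the position of the discriminant inside the cells free, and we choose it in \S\ref{sec:disc}. The map $f$ is smooth over $B_0$, but we only prove continuity along the singular fibres. These fibres are Lagrangian as rectifiable sets (Definition~\ref{def:lag}), and we do not claim that they have finitely many strata.

\medskip
The idea is to thicken the discriminant by an amount $\eps$ and then let $\eps$ tend to zero. For each $\eps$ we glue a closed symplectic orbifold out of local complete intersections in toric orbifolds. It contains the standard bundle outside a small neighbourhood of $\Delta$. Symplectic parallel transport identifies these orbifolds with each other, and it moves points in the base by a total of $O(\eps)$, so the projections to $B$ converge. The local equations are designed so that, after rescaling about any point of $\Delta$, the transport is asymptotic to the gradient flow of a real analytic K\"ahler potential. This is what makes the limit fibres Lagrangian.

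Several ingredients come from earlier work. The local equations are smooth versions of those in \cite{GS1,RZ}, and the affine spaces in which we embed pieces of $B$ are akin to those of \cite{Yam}. Cutting off small monomials goes back to \cite{Mik,Abo}, and smoothing normal crossings with cut-offs is as in \cite{TMZ}. Parallel transport was introduced to this subject by Ruan \cite{Ruan}. Taking a Liouville skeleton as a singular fibre is the idea of Evans and Mauri \cite{EM}.

\medskip
The paper is organised as follows. In \S\ref{sec:def} we recall simple affine manifolds and attach a toric orbifold to each cell. In \S\ref{sec:disc} we choose the discriminant. The approximating orbifolds are built in \S\ref{sec:approx}, with one estimate deferred to the Appendix, and the limit is taken in \S\ref{sec:limit}. We study the singular fibres in \S\ref{sec:fibres} and complete the proof in \S\ref{sec:section}. The last section discusses mirror pairs and some open questions.

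\section{Simple affine manifolds: definitions and examples}\label{sec:def}

Let $B$ be a closed topological $n$-manifold, decomposed into a finite complex $\PD$ of embedded convex polytopes with rational face directions, glued by integral affine maps. Here an affine map is called integral if its linear part is. For a cell $\tau$, let $\Lambda_\tau$ be its tangent lattice and $\St\tau$ its open star.

\begin{defi}[{\cite[Definition 1.2]{GS2}}]
We call $(B,\PD)$ a \textbf{tropical manifold} if for each vertex $v$ we are given a homeomorphism $A_v$ of $\St v$ onto an open subset of $\R^n$, which is an integral affine isomorphism on each maximal cell. We require that for each cell $\tau$ the map
\[
\pi_\tau:\St\tau\to\R^{n-\dim\tau},
\]
obtained from $A_v$ by dividing by the affine span of $\tau$, is independent of the vertex $v\in\tau$ up to an integral linear isomorphism.
\end{defi}

Fix $\tau$, and normalise the charts $A_v$, $v\in\tau$, so that they agree on one maximal cell containing $\tau$. If $\ed\subset\tau$ is an edge from $v$ to $v'$ with primitive direction $d_\ed$, then on $\St\tau$
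\[
A_{v'}=A_v+\varphi_\ed\,d_\ed,
\]
where $\varphi_\ed$ is a continuous function of $\pi_\tau$, integral linear on each cell. Its change of slope across a codimension one cell $\rho\supset\tau$ is an integer $\kappa_{\ed\rho}$, positive when $\varphi_\ed$ bends upwards. These are the monodromy constants of \cite[\S1.1]{GS2}.

Suppose that the pairs $\ed\subset\tau\subset\rho$ with $\kappa_{\ed\rho}\neq0$ form a union of non-empty products $\Omega_k\times R_k$, $k\in I_\tau$, where the $\Omega_k$ are disjoint and the $R_k$ are disjoint. Suppose also that $\kappa_{\ed\rho}=1$ for these pairs. We call the elements of $I_\tau$ the \textbf{sheets} of $\tau$. All edges in $\Omega_k$ then have the same convex function $\varphi_k$, and the $\varphi_k$ are linearly independent modulo affine functions. Summing along edge paths gives
\begin{equation}\label{eq:charts}
A_{v'}-A_v=\sum_{k\in I_\tau}\varphi_k\cdot\big(m_k(v')-m_k(v)\big).
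\end{equation}
Here $m_k(v)\in\Lambda_\tau$ is defined up to a common translation, and it increases by $d_\ed$ along $\ed\in\Omega_k$ and by $0$ along other edges. Let $M_k$ be the set of the $m_k(v)$, and let $\check M_k$ be the set of slopes of $\varphi_k$. For a face $\sigma\subset\tau$ put $M_k(\sigma)=\{m_k(v):v\in\sigma\}$. Let $\mathbf 1_k$ be the standard basis of $\Z^{I_\tau}$.

\begin{defi}
We call $(B,\PD)$ \textbf{positive and simple} if the above suppositions hold for each $\tau$, and each of the sets
\[
\bigcup_k M_k\times\{\mathbf 1_k\},\qquad \bigcup_k\check M_k\times\{\mathbf 1_k\}
\]
is the vertex set of a simplex with no other lattice points. We call it \textbf{unimodular} if the second simplex is always unimodular.
\end{defi}

This is \cite[Definitions 1.54 and 1.60]{GS1}, written in terms of charts. It implies that each $M_k$ is affinely independent and that the direction spaces of the $M_k$ are linearly independent. The same holds for the $\check M_k$. If $n\leq3$ there is at most one sheet and $\check M_k$ has at most three points, so $(B,\PD)$ is unimodular. From now on $(B,\PD)$ is positive and simple.

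\begin{ex}
With one sheet, the cases $(|M_k|,|\check M_k|)=(2,2)$, $(3,2)$ and $(2,3)$ are the focus-focus singularity, the negative vertex and the positive vertex. Gross \cite[\S3]{GBB} associates positive and simple manifolds, in every dimension, to maximally resolved Batyrev-Borisov complete intersections.
\end{ex}

\begin{lem}\label{lem:faces}
If a linear function attains its minimum on $\tau$ along the face $\sigma$, then it attains its minimum on $M_k$ exactly on $M_k(\sigma)$. Moreover, for any choice of $m_k\in M_k$ there is a vertex $v\in\tau$ with $m_k(v)=m_k$ for all $k$.
\end{lem}
\begin{proof}
Any vertex is joined to a given $v\in\sigma$ by an edge path along which the function does not increase. Hence $m_k(v)$ is a minimiser. Conversely, let $m$ be a minimiser. Perturb the function slightly so that $m$ is the only one. The perturbed function is minimised on $\tau$ at some $v\in\sigma$, so $m=m_k(v)$. For the last claim, use a linear function whose only minimiser on each $M_k$ is $m_k$.
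\end{proof}

For $j\in\check M_k$ put $a_{kj}=\varphi_k-\inner{j}{\pi_\tau}$. Embed $\St\tau$ in $\tilde B_\tau=\R^n\times\R^{I_\tau}$ by $(A_v,(\varphi_k)_k)$, and let $\tilde\Lambda_\tau$ be the standard lattice of $\tilde B_\tau$. By (\ref{eq:charts}), all the $A_v$ and $a_{kj}$ extend uniquely to integral affine maps on $\tilde B_\tau$, and this space does not depend on the choices made. The star becomes an open subset of
\[
\{\min\nolimits_j a_{kj}=0\ \text{for all}\ k\}.
\]
The $k$-th \textbf{wall} is the part of $\St\tau$ where the $k$-th minimum is attained more than once. For $m\in M_k$ there is a unique $e_{k,m}\in\tilde\Lambda_\tau$ with
\[
da_{lj}(e_{k,m})=\delta_{kl},\qquad dA_v(e_{k,m})=m_k(v)-m.
\]
Thus $e_{k,m}-e_{k,m'}=m'-m\in\Lambda_\tau$, and $A_v$ is the quotient of $\tilde B_\tau$ by the vectors $e_{k,m_k(v)}$.

Let $\tau\subset\tau'$. The sheets are read off from the constants $\kappa_{\ed\rho}$. So the sheets of $\tau'$ with $|M_k(\tau)|>1$ correspond bijectively to the sheets of $\tau$ for which $\varphi_k$ is not affine on $\St\tau'$. We call these the \textbf{common} sheets. The inclusion $\St\tau'\subset\St\tau$ extends to an integral affine map
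\[
P:\tilde B_{\tau'}\to\tilde B_\tau,
\]
which is the composition of two steps:
\begin{itemize}
\item the quotient by $e_{k,m}$ for each sheet of $\tau'$ with $M_k(\tau)=\{m\}$;
\item the inclusion of the subspace $a_{kj}=0$ for each sheet of $\tau$ such that $\varphi_k$ has a single slope $j$ on $\St\tau'$.
\end{itemize}
For a common sheet, $Pe_{k,m}=e_{k,m}$ when $m\in M_k(\tau)$. Each function $a_{kj}$ of $\tau$ belonging to a common sheet either pulls back to one of $\tau'$ or is positive on $\St\tau'$. The maps $P$ compose.

\medskip
Let $\tilde X_\tau$ be the toric symplectic orbifold over $\{a_{kj}\geq0\}\subset\tilde B_\tau$. Its points are pairs $(\mu,\theta)$, where $\theta\in\Hom(\tilde\Lambda_\tau,\R/2\pi\Z)$ is taken modulo the circles generated by those $da_{kj}$ with $a_{kj}(\mu)=0$. Its symplectic form is $\omega=d\inner{\mu}{d\theta}$.

Choose $m_k\in M_k$. Complete the $a_{kj}$ to a coordinate system by integral affine functions $u$ which are constant along every $e_{k,m_k}$. Then $\tilde X_\tau$ is a finite quotient of a product $\C^N\times\R^r\times T^r$, with coordinates $\sqrt{a_{kj}}\,e^{i\vartheta_{kj}}$ on $\C^N$, and
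\[
\theta(e_{k,m})=\sum_j\vartheta_{kj}-\theta(m-m_k).
\]
The last term is a character of $T^r$. We do all local computations on this cover. In the unimodular case the $da_{kj}$ are part of a lattice basis, so $\tilde X_\tau$ is a manifold.

\section{The discriminant locus}\label{sec:disc}

On the $k$-th wall we must decide which $m\in M_k$ provides the affine chart. We take the one for which a certain function $y_{k,m}$ is largest. Fix a smooth non-increasing function $\beta$ on $\R$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.

\begin{prop}\label{prop:y}
There is an open cover of $B$ by sets $V_\tau\Subset\St\tau$, such that $v\in V_v$ for each vertex, and $V_\tau$ meets $V_{\tau'}$ only if one cell contains the other. There are smooth functions $y_{k,m}$, for $k\in I_\tau$ and $m\in M_k$, defined near $\overline V_\tau$ in $\tilde B_\tau$, with the following properties. Call $m$ \emph{negligible} where $y_{k,m}\leq\max_{m'}y_{k,m'}-\frac12$.
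\begin{itemize}
\item[\textit{(i)}] Near each point of $\overline V_\tau$ there are a face $\sigma\subset\tau$ and a smoothly varying inner product $G$ on $\Lambda_\sigma\otimes\R$ such that every $m\notin M_k(\sigma)$ is negligible, and
\[
\partial_w(y_{k,m}-y_{k,m'})=G(w,m-m')\quad\text{for}\ w\in\Lambda_\sigma,\ \ m,m'\in M_k(\sigma).
\]
\item[\textit{(ii)}] Let $\tau\subset\tau'$. Near $\overline V_\tau\cap\overline V_{\tau'}$, every $m\notin M_k(\tau)$ is negligible. For common sheets and $m\in M_k(\tau)$, the function $y_{k,m}$ of $\tau'$ is the pull-back by $P$ of that of $\tau$.
\end{itemize}
\end{prop}

\begin{proof}
For each cell $\sigma$ let $K_\sigma=\sum\ell\log\ell$ be Guillemin's strictly convex potential \cite{Gui}. The sum is over non-negative affine functions $\ell$ defining the facets of $\sigma$. Let $t_\sigma$ be the composition of one chart $A_v$, $v\in\sigma$, with an affine projection onto the span of $\sigma$. For a sheet $k$ of a cell containing $\sigma$, let $\bar m$ be the barycentre of $M_k(\sigma)$ and put
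\[
y^\sigma_{k,m}=\begin{cases}(\partial_{m-\bar m}K_\sigma)\circ t_\sigma&\text{if}\ m\in M_k(\sigma),\\ -1&\text{otherwise.}\end{cases}
\]

Let $\sigma_0\subset\sigma$, $m'\in M_k(\sigma_0)$ and $m\in M_k(\sigma)\setminus M_k(\sigma_0)$. We have
\[
\partial_{m-m'}K_\sigma=\sum d\ell(m-m')(1+\log\ell).
\]
By Lemma~\ref{lem:faces}, the coefficients $d\ell(m-m')$ of the facets containing $\sigma_0$ are non-negative and not all zero. So this expression tends to $-\infty$ as one approaches a compact subset of the interior of $\sigma_0$. Close enough to such a subset we therefore have
\begin{equation}\label{eq:gap}
y^\sigma_{k,m}\leq-1+\text{the mean of}\ y^\sigma_{k,m'}\ \text{over}\ m'\in M_k(\sigma_0)
\end{equation}
for all $m\in M_k(\sigma)\setminus M_k(\sigma_0)$. The mean in (\ref{eq:gap}) is then at least the mean over $M_k(\sigma)$, which is zero. Hence (\ref{eq:gap}) holds for $m\notin M_k(\sigma)$ too.

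We define a partition of unity by induction on $d=\dim\sigma$. On $\St\sigma$ put
\[
\psi_\sigma=\Big(1-\sum_{\dim\sigma'<d}\psi_{\sigma'}\Big)\,\beta(|\pi_\sigma|/r_d),
\]
and extend by zero. Inductively, the sum in brackets is $1$ near the $(d-1)$-skeleton. So as $r_d\to0$ the support of $\psi_\sigma$ shrinks into a fixed compact subset of the interior of $\sigma$. Choose $r_d$ so small that:
\begin{itemize}
\item $\supp\psi_\sigma$ is compact in $\St\sigma$, and $t_\sigma$ maps it into the interior of $\sigma$;
\item it meets $\supp\psi_{\sigma'}$, for $\dim\sigma'\leq d$, only if $\sigma'\subset\sigma$;
\item on it, (\ref{eq:gap}) holds with $\sigma$ in the role of $\sigma_0$ and any larger cell in the role of $\sigma$, wherever the terms are defined.
\end{itemize}
The cells $\sigma$ with $b\in\supp\psi_\sigma$ form a chain. Let $\sigma_0$ be the smallest. Near $b$, every $\psi_\sigma$ is a smooth function of $\pi_{\sigma_0}$. It therefore extends canonically to $\tilde B_\tau$ for $\tau\supset\sigma_0$, and the extension is constant along $\Lambda_{\sigma_0}$.

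Choose open sets $\supp\psi_\tau\subset U'_\tau\Subset U_\tau\Subset\St\tau$, such that the closures of the $U_\tau$ meet only for nested cells. Let $V_\tau$ be $U_\tau$ minus the closures of the $U'_{\tau'}$ with $\tau'\supsetneq\tau$. These sets cover $B$, and $\overline V_\tau$ meets $\supp\psi_\sigma$ only if $\sigma\subset\tau$. Near $\overline V_\tau$ put
\[
y_{k,m}=\sum_{\sigma\subset\tau}\psi_\sigma\,y^\sigma_{k,m}.
\]
By (\ref{eq:gap}), property \textit{(i)} holds for the face $\sigma_0$, with $G$ the restriction of $\sum\psi_\sigma\operatorname{Hess}K_\sigma$. Property \textit{(ii)} holds because only faces of $\tau$ contribute near $\overline V_\tau\cap\overline V_{\tau'}$.
\end{proof}

\begin{defi}
A point $b\in V_\tau$ belongs to the \textbf{discriminant} $\Delta$ if, for some $k$, it lies on the $k$-th wall and $\max_m y_{k,m}(b)$ is attained more than once.
\end{defi}

By \textit{(ii)} this does not depend on $\tau$. By \textit{(i)}, $\Delta$ is a closed finite union of submanifolds of the open cells, of dimension at most $n-2$. It contains no vertex.

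Near $b\notin\Delta$ we use a chart $A_v$ such that $m_k(v)$ maximises $y_{k,m}(b)$ for every wall through $b$. Such a vertex exists by Lemma~\ref{lem:faces}. By (\ref{eq:charts}), any two such charts differ by an integral affine map. So $B_0=B\setminus\Delta$ is an integral affine manifold. Its structure is the given one in the maximal cells and near the vertices.

Near any point, the differences of the maximal $y_{k,m}$ and the differences of the vanishing $a_{kj}$ are part of a system of topological coordinates. In these coordinates $\Delta$ is the union over $k$ of products of two tropical hyperplanes and a linear space, as in \cite{RZ}.

\section{The approximating orbifolds}\label{sec:approx}

Fix a small $\delta>0$ and put $\delta_1=\delta^{1/(n+1)}$. Let $\eps=e^{-s}$, where $s\geq s_0$ and $s_0$ is large depending on $\delta$. The letters $C$ and $c$ denote positive constants independent of $\delta$ and $s$. Fix a non-decreasing function $g:[0,\infty)\to[0,1]$, smooth on $(0,\infty)$, with $g(t)=\sqrt t$ for $t\leq\frac14$ and $g(t)=1$ for $t\geq1$.

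We work near $V_\tau$, in the region where $\min_ja_{kj}<2\delta_1^2\eps$ for all $k$. For each sheet define
\begin{align*}
H_k&=\prod_jg(a_{kj}/\eps),&
\chi_k&=1-\prod_{j\neq j'}\big(1-\beta(a_{kj}/\eps)\beta(a_{kj'}/\eps)\big),\\
\alpha_k&=\frac{\sum_j\gamma_{kj}a_{kj}}{\sum_j\gamma_{kj}},&
\gamma_{kj}&=\prod_{j'}\beta\Big(\frac{a_{kj}-a_{kj'}}{\delta\eps}\Big),\\
p_{k,m}&=\frac{c_{k,m}e^{y_{k,m}/\eps}}{\sum_{m'}c_{k,m'}e^{y_{k,m'}/\eps}},&
c_{k,m}&=\prod_{m'}\beta\Big(\frac{y_{k,m'}-y_{k,m}}{\sqrt\eps}\Big).
\end{align*}
The function $\chi_k$ is $1$ when two of the $a_{kj}$ are at most $\eps$, and it vanishes away from the wall. The function $\alpha_k$ is a smoothed minimum, with
\[
0\leq\alpha_k-\min\nolimits_ja_{kj}\leq2\delta\eps,\qquad |d\alpha_k|\leq C.
\]
The $p_{k,m}$ are probability weights with $|dp_{k,m}|\leq C/\eps$. None of $H_k$, $\chi_k$, $\alpha_k$, $p_{k,m}$ changes if we discard an index $j$ with $a_{kj}\geq5\eps$, or a negligible $m$. Negligible $m$ have weight zero.

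Put $v_k=\sum_mp_{k,m}e_{k,m}$. Since $\alpha_k\leq4\delta_1^2\eps$, for small $\delta$ the equation
\begin{equation}\label{eq:hat}
\hat\mu=\mu-\sum_k\alpha_k(\mu)\,v_k(\hat\mu)
\end{equation}
is a contraction in $\hat\mu$. It has a unique solution near $\mu$, which depends smoothly on $\mu$ with bounded first derivatives. We shall evaluate the weights at $\hat\mu$ instead of $\mu$. The reason for this shift appears in Lemma~\ref{lem:kahler}. The point
\[
q_s(\mu)=\mu-\sum_k\big(\min\nolimits_ja_{kj}\big)\,v_k(\hat\mu)
\]
lies in $B$, within $C\eps$ of $\mu$.

\begin{defi}
Let $X_s^\tau\subset\tilde X_\tau$ be the set of $(\mu,\theta)$ with $q_s(\mu)\in V_\tau$ and
\begin{equation}\label{eq:main}
H_k(\mu)=\delta\,\chi_k(\mu)\sum_{m\in M_k}p_{k,m}(\hat\mu)\,e^{-i\theta(e_{k,m})}\qquad\text{for all}\ k\in I_\tau.
\end{equation}
\end{defi}

In the coordinates of \S\ref{sec:def}, equation (\ref{eq:main}) is the vanishing of the smooth function
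\[
E_k=\hat H_k-\delta\chi_kF_k,\qquad
\hat H_k=\prod_jg(a_{kj}/\eps)e^{i\vartheta_{kj}},\qquad
F_k=\sum_mp_{k,m}(\hat\mu)e^{i\theta(m-m_k)}.
\]
On $X^\tau_s$ we have $H_k\leq\delta$, hence $\min_ja_{kj}\leq\delta_1^2\eps$. So $q_s:X_s^\tau\to V_\tau$ is proper.

\begin{prop}\label{prop:est}
If $\delta$ is small and $s_0$ is large, the $E_k$ cut out $X_s^\tau$ transversally as a symplectic suborbifold of dimension $2n$. They identify its symplectic normal bundle with $\C^{I_\tau}$, whose complex structure is tamed by $\omega$. The unique symplectically normal vector $V$ with $\partial_sE_k+dE_k(V)=0$ for all $k$ satisfies
\begin{equation}\label{eq:speed}
|d\mu(V)|\leq C\eps.
\end{equation}
\end{prop}

The proof is a Poisson bracket estimate, given in the Appendix. From now on $\delta$ is fixed.

\begin{prop}\label{prop:glue}
\textit{(i)} Let $\tau\subset\tau'$. The relation $\mu=P\mu'$, $\theta'=\theta\circ P$ is the graph of a symplectomorphism between the parts of $X_s^{\tau'}$ and $X_s^\tau$ over $V_\tau\cap V_{\tau'}$, commuting with $q_s$. These maps glue the pieces to a closed symplectic orbifold $X_s$, with a continuous map $q_s:X_s\to B$.

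\textit{(ii)} If $U\Subset B_0$ is open and $s$ is large, then $q_s^{-1}(U)$ is canonically symplectomorphic to $X(U)$ over $U$.
\end{prop}

\begin{proof}
There are two situations in which a sheet can be eliminated.

(a) Suppose $a_{kj}\geq5\eps$ for all $j$ except $j_k$. Then $\chi_k=0$ and $\alpha_k=a_{kj_k}$, and (\ref{eq:main}) says that $a_{kj_k}=0$. So the $k$-th equation restricts us to the toric suborbifold over this hyperplane.

(b) Suppose $p_{k,m}(\hat\mu)=1$ for some $m$. Then $v_k=e_{k,m}$, and (\ref{eq:main}) says that $H_k=\delta\chi_k$ and $\theta(e_{k,m})=0$. When $H_k=0$, the second condition just selects a representative of $\theta$. Along a line parallel to $e_{k,m}$, the function $H_k$ increases from $0$ to $1$, strictly while $H_k\leq\delta$, and $\chi_k$ does not increase. So $H_k=\delta\chi_k$ has exactly one solution on each such line. Hence the solutions of the $k$-th equation correspond bijectively to the points of the toric orbifold over the quotient by $e_{k,m}$.

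The correspondence in (b) is smooth. Where $\chi_k=1$ no $a_{kj}$ vanishes. Where $\chi_k<1$, the equation expresses the smallest coordinate $\sqrt{a_{kj}}e^{i\vartheta_{kj}}$ as a smooth function of the others. In both (a) and (b) the form $d\inner{\mu}{d\theta}$ is preserved. The orbifold structures also agree, because $\tilde\Lambda_\tau=\Z e_{k,m}\oplus\ker da_{kj}$.

For \textit{(i)}, the sheets of $\tau$ which are not common are in situation (a). Those of $\tau'$ which are not common are in situation (b), by Proposition~\ref{prop:y}\textit{(ii)}. Eliminating them performs the two steps which make up $P$. For common sheets, the functions $H_k$, $\chi_k$, $\alpha_k$ and $p_{k,m}$ correspond under $P$. By uniqueness in (\ref{eq:hat}), $P$ commutes with $\mu\mapsto\hat\mu$. So the remaining equations and the maps $q_s$ correspond. The cocycle condition holds because the maps $P$ compose. The result is Hausdorff and compact because each piece is proper over its open set $V_\tau$.

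For \textit{(ii)}, near a point of $B_0$ and for large $s$, every sheet is in situation (a) or (b). Let $A_v$ be an affine chart at that point. Eliminating all sheets gives the map $(\mu,\theta)\mapsto(A_v(\mu),\theta)$, where $\theta$ is normalised to vanish on the $e_{k,m_k(v)}$. We have $A_v(\mu)=A_v(q_s(\mu))$. A different admissible $v$ changes $m_k(v)$ only for sheets in situation (a), and the resulting point of $X(U)$ is the same.
\end{proof}

\section{The limit fibration}\label{sec:limit}

The relations in Proposition~\ref{prop:glue} do not involve $s$. So the forms $\omega$ pull back to a single closed $2$-form on the total space of the family $(X_s)_{s\geq s_0}$. Its kernel is spanned in each chart by $\partial_s+V$. The flow of this vector field gives symplectomorphisms
\[
\Psi_s:X\to X_s,\qquad\text{where}\ X:=X_{s_0}.
\]

\begin{prop}\label{prop:limit}
The maps $q_s\circ\Psi_s$ converge uniformly to a continuous map $f:X\to B$. If $f(z)=b\in V_\tau$, then for large $s$
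\begin{equation}\label{eq:close}
|\mu(\Psi_sz)-b|\leq C\eps.
\end{equation}
The set $f^{-1}(B_0)$ is symplectomorphic to $X(B_0)$ over $B_0$.
\end{prop}
\begin{proof}
By (\ref{eq:speed}), as long as a trajectory stays in one chart, $\mu$ changes after time $s$ by at most $\int_s^\infty Ce^{-t}dt=C\eps$. Also $|q_s-\mu|\leq C\eps$. Once $C\eps$ is less than a Lebesgue number of the cover, each trajectory stays in one chart forever. This proves the convergence and (\ref{eq:close}).

For $U\Subset B_0$, the identifications $q_s^{-1}(U)\cong X(U)$ pull the symplectic form of $X(U)$ back to the $2$-form on the total space. They are therefore constant along trajectories. So on $f^{-1}(U)$ their composition with $\Psi_s$ is independent of $s$ for large $s$, and it is a symplectomorphism onto $X(U)$ over $U$.
\end{proof}

\section{The singular fibres}\label{sec:fibres}

\begin{defi}\label{def:lag}
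A compact subset $K$ of a symplectic manifold is \textbf{isotropic} if it is a countable union of compact sets $K_l$, each contained in a $C^1$ submanifold whose tangent space is isotropic at every point of $K_l$. It is \textbf{Lagrangian} if moreover its topological dimension is half that of the manifold. In an orbifold these conditions refer to uniformising charts.
\end{defi}

An isotropic set in a $2n$-manifold has Hausdorff and topological dimension at most $n$. By Baire's theorem, every $C^1$ submanifold contained in it is isotropic in the usual sense.

\medskip
Fix $b\in V_\tau$ and take it as the origin of $\tilde B_\tau$. Let $J_k$ be the set of $j$ with $a_{kj}(b)=0$, and let $M_k(b)$ be the set of $m$ maximising $y_{k,m}(b)$. Eliminate the sheets with $|J_k|=1$, as in (a) above. For the others choose $m_k\in M_k(b)$, and let $\Lambda_b$ be the real span of all the $m-m_k$ with $m\in M_k(b)$. Proposition~\ref{prop:y} gives an inner product $G$ on $\Lambda_b$.

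Complete the $a_{kj}$, $j\in J_k$, to coordinates by integral functions $\eta$ and $\xi$ which are constant along the $e_{k,m_k}$. We take $\eta$ to restrict to coordinates on $\Lambda_b$, and $\xi$ to be constant along $\Lambda_b$. We regard $\eta$ as a vector in $\Lambda_b$. We pass to the corresponding finite cover, and from now on $j$ ranges over $J_k$.

Now \emph{rescale}, dividing $\mu$ and $\omega$ by $\eps$, and write $x_{kj}=\sqrt{a_{kj}}e^{i\vartheta_{kj}}$ in the new coordinates. On any bounded set, and for small $\eps$, the functions $H_k$, $\chi_k$, $\alpha_k$ no longer depend on $\eps$. Only the $m\in M_k(b)$ have non-zero weight, and their weights are proportional to
\[
\exp\big((y_{k,m}-y_{k,m_k})(\eps\hat\mu)/\eps\big).
\]
This expression is smooth across $\eps=0$, and hence so are the $E_k$. Let $Y_\eps$ be their zero set. The proof of Proposition~\ref{prop:est} applies verbatim at $\eps=0$. So the $Y_\eps$ form a smooth family of symplectic manifolds, and the transport field becomes the smooth vector field
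\[
W=-\eps\partial_\eps+\mu\partial_\mu+V,\qquad |d\mu(V)|\leq C,
\]
on the total space. Here $V$ is the symplectically normal vector which makes $W$ tangent to the family. The flow of $W$ for time $t$ multiplies the rescaled form on the slices by $e^t$. On $Y_0$, the field $W$ is the Liouville field of $\lambda=\inner{\mu}{d\theta}$.

Fix a large $s_1$ and put $\eps_1=e^{-s_1}$. By (\ref{eq:close}), $\Psi_{s_1}$ identifies $f^{-1}(b)$, lifted to the cover, with
\[
K=\{z\in Y_{\eps_1}:\ \text{the forward $W$-trajectory of $z$ is bounded}\}.
\]

Let $\Xi$ be the list of the functions $a_{kj}-a_{kj'}$ and $\xi$. They generate a torus action which preserves every $E_k$. Hence $W\Xi=\Xi$, and bounded trajectories lie in $L_\eps=Y_\eps\cap\{\Xi=0\}$. Let $\bar a_k$ be the mean of the $a_{kj}$. Near $L_\eps$ all the $a_{kj}$ are small and close to each other, so $\hat H_k=\prod_jx_{kj}$, $\chi_k=1$ and $\alpha_k=\bar a_k$.

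Define $E_k^\flat$ near $\{\Xi=0\}$ as $E_k$, but with the weights computed from
\[
\mu^\flat=\sum_k\bar a_ke_{k,m_k}+\eta
\]
instead of $\mu$. Let $Y^\flat_\eps$ and $W^\flat$ be the corresponding family and vector field.

\begin{lem}\label{lem:flat}
Near $L_\eps$ the set $Y_\eps^\flat$ is a symplectic manifold, and it meets $\{\Xi=0\}$ in $L_\eps$. Along $L_\eps$, the field $W-W^\flat$ is tangent to the torus orbits. In particular $K$ is also the set of points of $L_{\eps_1}$ with bounded $W^\flat$-trajectory.
\end{lem}
\begin{proof}
The weights are smooth functions of $\mu$, and $\mu-\mu^\flat$ is linear in $\Xi$. Hence
\begin{equation}\label{eq:hadamard}
E_k-E_k^\flat=\sum_lh_{kl}\,\Xi_l
\end{equation}
with smooth invariant functions $h_{kl}$. So on $\{\Xi=0\}$ the two systems have the same values, the same $\eps$-derivatives and the same Poisson brackets. Their Hamiltonian vector fields differ there by generators of the torus. Both $W$ and $W^\flat$ are torus invariant, so their trajectories in $\{\Xi=0\}$ agree up to the action.
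\end{proof}

\begin{lem}\label{lem:kahler}
There are complex coordinates in which $Y_0^\flat$ is an open subset of the affine variety
\begin{equation}\label{eq:Yb}
Y_b=\Big\{\prod_{j\in J_k}X_{kj}=\delta\sum_{m\in M_k(b)}z^{m-m_k}\ \text{for all}\ k\Big\}\subset\C^{N}\times(\C^\ast)^r,
\end{equation}
where $N=\sum|J_k|$. On $Y_0^\flat$, the field $W^\flat$ is the gradient of a real analytic K\"ahler potential $\Phi$ for $\omega$.
\end{lem}
\begin{proof}
Let $\hat\eta$ be the solution of (\ref{eq:hat}) for the point $\mu^\flat$ at $\eps=0$. Put
\[
\nu_k=\log\sum_me^{G(m-m_k,\hat\eta)},\qquad \bar m_k=\sum_mp_{k,m}(m-m_k).
\]
Then $\hat\eta\in\Lambda_b$, $p_{k,m}=e^{G(m-m_k,\hat\eta)-\nu_k}$, and (\ref{eq:hat}) reads
\[
\eta=\hat\eta-\sum_k\bar a_k\bar m_k.
\]
In the region where all $\bar a_k<2\delta_1^2$, we may use $\hat\eta$ as a coordinate in place of $\eta$. Let $\theta'$ be the angles conjugate to $\xi$. Declare the following functions to be holomorphic:
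\[
X_{kj}=x_{kj}e^{\nu_k/|J_k|},\qquad z^w=e^{G(w,\hat\eta)+i\theta(w)}\ \ (w\in\Lambda_b\ \text{integral}),\qquad e^{\xi+i\theta'}.
\]
Then $e^{\nu_k}E_k^\flat=0$ is the equation in (\ref{eq:Yb}).

Normalise $d^c$ by $d^c\re h=d\im h$ for holomorphic $h$. We have
\[
d^c\nu_k=d\theta(\bar m_k),\qquad
\tfrac12d^ca_{kj}=a_{kj}\Big(d\vartheta_{kj}-\frac{d^c\nu_k}{|J_k|}\Big),\qquad
\tfrac12d^cG(\hat\eta,\hat\eta)=\inner{\hat\eta}{d\theta}.
\]
Therefore the real analytic function
\[
\Phi=\tfrac12\sum_{k,j}a_{kj}+\tfrac12G(\hat\eta,\hat\eta)+\tfrac12|\xi|^2
\]
satisfies
\[
d^c\Phi=\sum a_{kj}\,d\vartheta_{kj}+\Big\langle\hat\eta-\sum_k\bar a_k\bar m_k,\,d\theta\Big\rangle+\inner{\xi}{d\theta'}=\lambda.
\]
The $(1,1)$-form $dd^c\Phi=\omega$ is non-degenerate on this connected region and positive where $x=0$. So it is K\"ahler. On a complex submanifold, the Liouville field of $d^c\Phi$ is the gradient of $\Phi$.
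\end{proof}

\begin{prop}\label{prop:iso}
The fibre $f^{-1}(b)$ is isotropic.
\end{prop}
\begin{proof}
We first show that every bounded trajectory of $W^\flat$ in $\{\Xi=0\}$ converges to a zero of $\grad\Phi$ in $L_0$. Trivialise the family $Y^\flat_\eps$ near the compact set $L_0\cap\{|\mu|\leq C\}$. A trajectory then solves $\dot z=\grad\Phi+O(\eps)$, $\dot\eps=-\eps$. For a large constant $C'$, the real analytic function $\Theta=\Phi-C'\eps^2$ satisfies
\[
\dot\Theta\geq c'\big(|\grad\Phi|^2+\eps^2\big)\geq c''\,|d\Theta|\,|(\dot z,\dot\eps)|
\]
with $c',c''>0$. So $\Theta$ increases to a limit $\Theta_\infty$, and the accumulation points of the trajectory are critical. Near such a point, \L ojasiewicz's inequality \cite{Loj} gives $|\Theta_\infty-\Theta|^{\varkappa}\leq\mathrm{const}\cdot|d\Theta|$ for some $\varkappa\in(0,1)$. Thus $(\Theta_\infty-\Theta)^{1-\varkappa}$ decreases at a rate at least proportional to the speed. Hence the trajectory has finite length and converges.

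Let $z_0$ be one of these zeros. We apply the centre-stable manifold theorem \cite[Theorem III.7]{Shub} to the time-one map of $W^\flat$ on the total space. It gives a locally invariant $C^1$ disc $D$ through $z_0$, tangent to the generalised eigenspaces with eigenvalues of modulus at most $1$. The disc contains every point whose forward orbit stays in a small closed ball $O$ about $z_0$. Since $W^\flat\eps=-\eps$, it is transverse to the slices $\eps=\mathrm{const}$.

Use an adapted norm and take $O$ small. Then along an orbit which stays in $O$, vectors tangent to $D$ grow by a factor at most $e^{t/4}$ in $t$ steps. Let $w,w'$ be tangent to a slice of $D$ at a point of such an orbit. The flow multiplies $\omega(w,w')$ and $d\Xi(w)$ by $e^t$. Letting $t\to\infty$ gives
\begin{equation}\label{eq:vanish}
\omega(w,w')=0,\qquad d\Xi(w)=0.
\end{equation}

Cover the zeros in $L_0\cap\{|\mu|\leq C\}$ by the interiors of finitely many such balls. For each ball $O$ and each integer $l$, consider the compact set of points of $K$ whose orbit lies in $O$ from step $l$ on. By the first paragraph these sets cover $K$. Flowing a slice of $D$ backwards for time $l$, we see that each of them lies in a $C^1$ submanifold of $Y^\flat_{\eps_1}$ whose tangent spaces at the points of the set satisfy (\ref{eq:vanish}). By (\ref{eq:hadamard}) and (\ref{eq:vanish}), these tangent spaces are also tangent to $Y_{\eps_1}$. A tubular projection onto $Y_{\eps_1}$ now gives a $C^1$ submanifold of $Y_{\eps_1}$ which contains the set and has the same tangent spaces along it.
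\end{proof}

In the next statement and in the Theorem, $Y_b$ stands for the quotient of (\ref{eq:Yb}) by the finite deck group. All the steps of the proof are equivariant.

\begin{prop}\label{prop:coh}
The \v Cech cohomology of $f^{-1}(b)$ is isomorphic to $H^\ast(Y_b)$. In particular $f^{-1}(b)$ is connected.
\end{prop}
\begin{proof}
Take $R>C$, so that $W|\mu|^2>0$ where $|\mu|\geq R$. For small $\eps\geq0$ the sets $N_\eps=Y_\eps\cap\{|\mu|\leq R\}$ form a trivial family of compact manifolds with boundary, and $W$ crosses their boundaries outwards. So the sets $\Psi_s^{-1}(N_\eps)$ decrease to $f^{-1}(b)$ through inclusions which are homotopy equivalences. Hence the fibre has the \v Cech cohomology of $N_0$.

Apply the same argument to the flow on $Y_0$ and on its invariant subset $L_0$. It shows that both $N_0$ and $L_0$ have the cohomology of the set of points of $Y_0$ with bounded trajectory. Finally, $L_0$ is the subset of $Y_b$ where $\xi=0$ and $|X_{kj}|$ is independent of $j$. It is a deformation retract of $Y_b$: shrink $\xi$ and the differences $|X_{kj}|^2-|X_{kj'}|^2$ to zero, keeping the arguments and the products fixed. The variety $Y_b$ is connected because its dense open subset where no $X_{kj}$ vanishes is connected.
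\end{proof}

\begin{ex}
At a negative vertex $Y_b=\{X_0X_1=\delta(1+z_1+z_2)\}$, and at a positive vertex $Y_b=\{X_0X_1X_2=\delta(1+z)\}$. The fibres have Euler characteristic $-1$ and $+1$, as in \cite{TMS}.
\end{ex}

\section{The section and the first Chern class}\label{sec:section}

The map $\theta\mapsto-\theta$ conjugates the equations (\ref{eq:main}) and respects the gluing. It defines anti-symplectic involutions of the $X_s$ which commute with the transport. So it gives an involution of $X$ which preserves $f$ and is fibrewise inversion on $X(B_0)$.

Let $S_s\subset X_s$ be the locus $\theta=0$. There $F_k=1$. So for each $k$, either no $a_{kj}$ vanishes, or $\chi_k=0$ and exactly one does. In the second case, the equation forces the corresponding complex coordinate to be non-negative at nearby fixed points of the involution. It follows that $S_s$ avoids the orbifold points and is a union of components of the fixed locus. Thus $S=S_{s_0}$ is a closed Lagrangian submanifold, $\Psi_s(S)=S_s$, and $S$ is the zero section over $B_0$.

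\begin{prop}\label{prop:section}
The map $f|_S:S\to B$ is a homeomorphism. Every fibre of $f$ has dimension $n$. The set $f^{-1}(\Delta)$ is nowhere dense and separates no connected open subset of $X$.
\end{prop}
\begin{proof}
Use the notation of \S\ref{sec:fibres}. On $L_\eps\cap\{\theta=0\}$ we have $W=W^\flat$, since both fields are tangent to $\{\theta=0\}$ and their difference is tangent to a torus orbit. The set $Y_0^\flat\cap\{\theta=0\}$ is given by $\prod_ja_{kj}=\delta^2$, with $\hat\eta$ and $\xi$ free. On it $\Phi$ has a single critical point, a non-degenerate minimum. So inside $\{\theta=0\}$ this point is a hyperbolic zero of $W^\flat$ with a one-dimensional stable manifold, transverse to the slices. Since bounded trajectories converge, exactly one point of $S$ lies over $b$. As $S$ is compact, $f|_S$ is a homeomorphism.

The mod $2$ Thom class of $S$ is non-zero on every smooth fibre. Every neighbourhood of $f^{-1}(b)$ contains smooth fibres, so this class is non-zero in $\check H^n(f^{-1}(b);\Z/2)$. Together with Proposition~\ref{prop:iso}, this shows that the fibre has dimension $n$.

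For a map of compact metric spaces, the dimension of the source is at most that of the target plus the largest dimension of a fibre \cite[Theorem VI.7]{HW}. So $\dim f^{-1}(\Delta)\leq2n-2$. A closed set of this dimension is nowhere dense and separates no connected $2n$-manifold \cite[Theorem IV.4]{HW}. We apply this in uniformising charts.
\end{proof}

\begin{prop}\label{prop:c1}
The square of the canonical bundle of $X$ is trivial. If $B$ is orientable, the canonical bundle itself is trivial.
\end{prop}
\begin{proof}
Let $U\Subset V_\tau$ be a small ball, so that $\Psi_s(f^{-1}(U))\subset X_s^\tau$ for large $s$. Consider the complex volume form
\[
\bigwedge d\big(\sqrt{a_{kj}}e^{i\vartheta_{kj}}\big)\wedge\bigwedge(du+i\,d\theta).
\]
By Proposition~\ref{prop:est}, dividing it by $\bigwedge dE_k$ gives a trivialisation of the canonical bundle of $X_s^\tau$, well defined up to homotopy. The deck group preserves both forms. Over a point in the interior of a maximal cell, and for large $s$, all sheets are in situation (a), and the quotient is translation invariant along the fibre. Since $U\cap B_0$ is connected, we obtain a trivialisation over $f^{-1}(U)$ which is homotopic to the translation invariant one on each smooth fibre.

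Suppose $B$ is oriented. Then $S$ is an oriented Lagrangian, so a volume form on $S$ trivialises the canonical bundle along $S$. Multiply each local trivialisation by a function on $U$ so that it agrees with this one along $S$. The ratio of two local trivialisations is then a $\C^\ast$-valued function which equals $1$ on $S$ and is null-homotopic on each smooth fibre. Over $B_0$ it has a unique logarithm vanishing on $S$. This logarithm extends continuously across $f^{-1}(\Delta)$, because that set is nowhere dense and does not separate locally. The logarithms form a cocycle, so a partition of unity on $B$ patches the trivialisations. In general the same argument applies to their squares.
\end{proof}

We can now collect the results.

\begin{thm}\label{thm:main}
The discriminant $\Delta$ of \S\ref{sec:disc} and the map $f:X\to B$ of \S\ref{sec:limit} have properties \textit{(i)}--\textit{(v)} of the Introduction.
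\end{thm}
\begin{proof}
Property \textit{(i)} follows from Propositions~\ref{prop:limit} and \ref{prop:section}, and \textit{(ii)} from Propositions~\ref{prop:iso}, \ref{prop:coh} and \ref{prop:section}. Properties \textit{(iii)} and \textit{(iv)} were proved in this section. In the unimodular case each $\tilde X_\tau$ is a manifold, and so is $X_s^\tau$ by Proposition~\ref{prop:est}. This gives \textit{(v)}.
\end{proof}

\section{Mirror pairs and further questions}

An integral tropical manifold with a polarisation has a discrete Legendre transform $(\check B,\check\PD)$. The transform exchanges the sets $M_k$ and $\check M_k$, and so preserves positivity and simplicity \cite[\S\S1.4--1.5]{GS1}. Theorem~\ref{thm:main} applies to both sides.

\begin{cor}
In every dimension, both members of a Legendre dual pair of closed, positive and simple tropical manifolds are bases of Lagrangian torus fibrations on closed symplectic orbifolds, with a Lagrangian section and a codimension two discriminant. This applies in particular to the simple Batyrev-Borisov pairs of \cite{GBB}.
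\end{cor}

We leave two questions open. When $(B,\PD)$ is the intersection complex of a toric degeneration, we expect $X$ to be symplectomorphic to the general fibre. We have not proved this. It would also be interesting to know whether the potentials $\Phi$ can always be made Morse-Bott, so that the singular fibres have finitely many strata. Finally, our fibrations are not claimed to be special Lagrangian. For those, Joyce \cite{Joyce} predicts that the discriminant generically has codimension one.

\section{Appendix to Proposition \ref{prop:est}}

We work at a point of $X_s^\tau$, with the face $\sigma$ and the inner product $G$ of Proposition~\ref{prop:y}\textit{(i)}. Finitely many such neighbourhoods cover $\overline V_\tau$, so all constants are uniform. Changing the base points $m_k$ multiplies $E_k$ by a function of modulus one, so we may assume $m_k\in M_k(\sigma)$. Split the coordinates $u$ as $(\eta,\xi)$, where $\eta$ restricts to coordinates on $\Lambda_\sigma$ and $\xi$ is constant along $\Lambda_\sigma$. The $E_k$ do not involve the angles conjugate to $\xi$. We use the Poisson bracket of $\omega/\eps$, with the sign for which $i\{x,\bar x\}=1$ when $x=\sqrt{a/\eps}\,e^{i\vartheta}$.

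Let $D_k$ be the product of the $g(a_{kj}/\eps)$ with the smallest factor omitted, and put $\Gamma_k=D_k+\delta$. The smallest factor is at most $\delta_1$, so
\begin{equation}\label{eq:A1}
|\hat H_k|=\delta\chi_k|F_k|\leq\delta_1D_k.
\end{equation}
If $\chi_k<1$ then all but one of the $a_{kj}$ exceed $\eps$, so $D_k=1$. We claim that for $t\in\C^{I_\tau}$ and $E_t=\sum t_kE_k$,
\begin{equation}\label{eq:A2}
i\{E_t,\bar E_t\}\geq c\sum_k|t_k|^2\Gamma_k^2.
\end{equation}

First, the $\hat H_k$ for different $k$ depend on different variables, and
\[
i\{\hat H_k,\overline{\hat H_k}\}=\sum_j(g^2)'(a_{kj}/\eps)\prod_{j'\neq j}g(a_{kj'}/\eps)^2\geq D_k^2.
\]

Next, for $w\in\Lambda_\sigma\otimes\C$ put $\zeta(w)=G(w,d\eta)/\eps+i\,d\theta(w)$. The Poisson pairing of these covectors is $i\{\zeta(w),\overline{\zeta(w)}\}=2G(w,\bar w)$. The $\alpha_k$ do not depend on $\eta$, and $dv_k$ takes values in $\Lambda_\sigma\otimes\R$. So by (\ref{eq:hat}), the derivative of $\hat\mu$ along $\Lambda_\sigma$ stays in $\Lambda_\sigma\otimes\R$ and is the identity up to $O(\delta_1^2)$. Derivatives of the cut-offs $c_{k,m}$ occur only with weights of size $O(e^{-1/\sqrt\eps})$. Hence the differential of $F_k$ in the variables $(\eta,\theta)$ is
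\[
\zeta(w_k)+O(|F_k|+\delta_1),\qquad w_k=\sum_mp_{k,m}e^{i\theta(m-m_k)}(m-m_k),
\]
where the error is measured in the basis $d\eta/\eps$, $d\theta$. Using (\ref{eq:A1}), we obtain
\[
dE_k=d\hat H_k-\delta\chi_k\zeta(w_k)+\mathcal R_k+\mathcal R'_k.
\]
Here $\mathcal R_k$ is a combination of $d\eta/\eps$ and $d\theta$ with coefficients $O(\delta_1\Gamma_k)$. The term $\mathcal R_k'$ is a combination of the $da_{lj}/\eps$ and $d\xi/\eps$ with coefficients $O(\delta)$.

The terms $\zeta(w_k)$ and $\mathcal R_k$ pair to zero with $d\hat H_l$, $\mathcal R_l'$ and their conjugates. The terms $\mathcal R'_k$ and their conjugates pair to zero with each other. The pairing of $\mathcal R'_k$ with $d\hat H_l$ or its conjugate is $O(\delta|\hat H_l|)=O(\delta_1\Gamma_k\Gamma_l)$. Therefore, with $w=\sum t_k\chi_kw_k$,
\[
i\{E_t,\bar E_t\}\geq\sum_k|t_k|^2D_k^2+2\delta^2G(w,\bar w)-C\delta_1\sum_k|t_k|^2\Gamma_k^2.
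\]
The $w_k$ lie in independent subspaces, so $G(w,\bar w)\geq c\sum|t_k|^2\chi_k^2|w_k|^2$. Since $M_k$ is affinely independent and $\sum_mp_{k,m}=1$, we have $|w_k|+|F_k|\geq c$. If $\chi_k=1$, this and (\ref{eq:A1}) give $\delta\leq C(\delta|w_k|+D_k)$. If $\chi_k<1$, then $D_k=1$. In both cases $D_k+\delta\chi_k|w_k|\geq c\,\Gamma_k$. This proves (\ref{eq:A2}) for small $\delta$.

Now $2\{\re E_t,\im E_t\}=i\{E_t,\bar E_t\}$. So (\ref{eq:A2}) shows that the differentials of the $\re E_k$ and $\im E_k$ are independent, and that the Poisson pairing on their span is non-degenerate and tames the complex structure. This proves the first two assertions.

It remains to prove (\ref{eq:speed}). At a fixed point of $\tilde X_\tau$ we have $\partial_s\hat H_k=O(|\hat H_k|)$, $\partial_s\chi_k=O(1)$ and $\partial_s\alpha_k=O(\delta\eps)$. At a fixed $\hat\mu$, the derivative $\partial_sp_{k,m}$ is bounded, because $re^{-r}$ is bounded for $r\geq0$. By (\ref{eq:hat}), it follows that $\partial_s\hat\mu=O(\eps)$. Hence $|\partial_sE_k|\leq C\delta\leq C\Gamma_k$ on $X^\tau_s$.

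At the given point, $V$ is the Hamiltonian vector of $\re E_t$ for some constant $t$. By (\ref{eq:A2}),
\[
c\sum_k|t_k|^2\Gamma_k^2\leq|dE_t(V)|=\Big|\sum_kt_k\partial_sE_k\Big|\leq C\sum_k|t_k|\Gamma_k.
\]
So $|t_k|\leq C/\Gamma_k\leq C/\delta$. Finally, the components of $d\mu(V)/\eps$ are, up to sign, the derivatives of $\re E_t$ along the generators of the torus. Those of $E_k$ are $O(\delta)$, and (\ref{eq:speed}) follows. \qed

\begin{thebibliography}{99}

\bibitem{Abo} M.~Abouzaid. Homogeneous coordinate rings and mirror symmetry for toric varieties. \emph{Geom. Topol.} \textbf{10}, 2006.

\bibitem{AAK} M.~Abouzaid, D.~Auroux and L.~Katzarkov. Lagrangian fibrations on blowups of toric varieties and mirror symmetry for hypersurfaces. \emph{Publ. Math. IH\'ES} \textbf{123}, 199--282, 2016.

\bibitem{CBM1} R.~Casta\~no-Bernard and D.~Matessi. Semi-global invariants of piecewise smooth Lagrangian fibrations. \emph{Q. J. Math.} \textbf{61}, 2010. Preprint version, March 2006.

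\bibitem{CBM2} R.~Casta\~no-Bernard and D.~Matessi. Lagrangian 3-torus fibrations. \emph{J. Differential Geom.} \textbf{81}, 483--573, 2009.

\bibitem{Dui} J.~J. Duistermaat. On global action-angle coordinates. \emph{Comm. Pure Appl. Math.} \textbf{33}, 1980.

\bibitem{EM} J.~D. Evans and M.~Mauri. Constructing local models for Lagrangian torus fibrations. \emph{Ann. H. Lebesgue} \textbf{4}, 537--570, 2021.

\bibitem{FP} J.~Fern\'andez de Bobadilla and T.~Pe\l ka. Fibrations by Lagrangian tori for maximal Calabi-Yau degenerations and beyond. arXiv:2312.13248.

\bibitem{TMS} M.~Gross. Topological mirror symmetry. \emph{Invent. Math.} \textbf{144}, 75--137, 2001.

\bibitem{GBB} M.~Gross. Toric degenerations and Batyrev-Borisov duality. \emph{Math. Ann.} \textbf{333}, 2005. arXiv:math/0406171.

\bibitem{GS1} M.~Gross and B.~Siebert. Mirror symmetry via logarithmic degeneration data I. \emph{J. Differential Geom.} \textbf{72}, 169--338, 2006.

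\bibitem{GS2} M.~Gross and B.~Siebert. From real affine geometry to complex geometry. \emph{Ann. of Math.} \textbf{174}, 2011. arXiv:math/0703822.

\bibitem{Gui} V.~Guillemin. Kaehler structures on toric varieties. \emph{J. Differential Geom.} \textbf{40}, 1994.

\bibitem{HW} W.~Hurewicz and H.~Wallman. \emph{Dimension Theory}. Princeton University Press, 1941.

\bibitem{Joyce} D.~Joyce. Singularities of special Lagrangian fibrations and the SYZ conjecture. \emph{Comm. Anal. Geom.} \textbf{11}, 859--907, 2003.

\bibitem{Loj} S.~\L ojasiewicz. Sur les trajectoires du gradient d'une fonction analytique. \emph{Seminari di Geometria 1982--1983}, Universit\`a di Bologna, 1984.

\bibitem{Mik} G.~Mikhalkin. Decomposition into pairs-of-pants for complex algebraic hypersurfaces. \emph{Topology} \textbf{43}, 2004.

\bibitem{Ruan} W.-D. Ruan. Lagrangian torus fibration and mirror symmetry of Calabi-Yau hypersurface in toric variety. arXiv:math/0007028.

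\bibitem{RZ} H.~Ruddat and I.~Zharkov. Compactifying torus fibrations over integral affine manifolds with singularities. \emph{2019--20 MATRIX Annals}, 2021. arXiv:2003.08521.

\bibitem{Shub} M.~Shub. \emph{Global Stability of Dynamical Systems}. Springer, 1987.

\bibitem{SYZ} A.~Strominger, S.-T. Yau and E.~Zaslow. Mirror symmetry is $T$-duality. \emph{Nuclear Phys. B} \textbf{479}, 243--259, 1996.

\bibitem{TMZ} M.~Farajzadeh Tehrani, M.~McLean and A.~Zinger. The smoothability of normal crossings symplectic varieties. arXiv:1410.2573.

\bibitem{Yam} Y.~Yamamoto. Tropical contractions to integral affine manifolds with singularities. arXiv:2105.10141.

\end{thebibliography}

\end{document}
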